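\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\pf}{\noindent{\it Proof.}~}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\Large Kneser--Poulsen type inequalities for the Wiener sausage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\it key words}: Wiener sausage, Brownian bridge, contraction, Kneser--Poulsen conjecture, thermal capacity, hitting time, random walk representation

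\begin{abstract}
We compare the volumes of Wiener sausages swept by different sets, or pinned at different points. The inequalities hold at every time and in every dimension, with no error term. The expected volume does not increase when the sweeping compact set is replaced by its image under a 1-Lipschitz map, and all cases of equality are found. For a free or pinned sausage swept by balls, it does not increase when the centres, which may depend on time, are contracted continuously. In particular, the expected volume of the sausage of a ball along the bridge from $0$ to $x$ is nondecreasing in $|x|$. For the closed bridge and a set of arbitrary shape, every continuous rigid motion of the set increases the volume in the order given by Laplace transforms.
\end{abstract}

\section{Introduction}

Let $B_s$ be a standard Brownian motion in $\R^d$, $d\ge1$, with law $P_z$ when started at $z$, and write $P=P_0$. For a compact set $K\subset\R^d$ and $t>0$ put
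$$
S_t(K)=\bigcup_{0\le s\le t}(B_s+K),\qquad V_t(K)=E[\Vol S_t(K)].
$$
Thus $S_t(K)$ is the Wiener sausage swept by $K$. Let $\sigma_K=\inf\{s\ge0:B_s\in K\}$, let $U(r)$ be the open ball of radius $r$ about the origin, and let $b_s=B_s-(s/t)B_t$ be the bridge from $0$ to $0$ of duration $t$.

A {\it contraction} is a map $f$ with $|f(x)-f(y)|\le|x-y|$. A set is {\it polar} if, from every starting point, it is almost surely not visited at any positive time. We write $K^*$ for the set of $x\in K$ such that $K\cap(x+\overline{U(\e)})$ is non-polar for every $\e>0$. The set $K^*$ is compact, and $K\setminus K^*$ is polar because it is covered by countably many polar sets.

Our first theorem concerns the dependence of the sausage on $K$.

\begin{Thm}\label{thm1}
Let $K\subset\R^d$ be compact, let $f:K\to\R^d$ be a contraction, and let $t>0$.
\begin{enumerate}
\item[{\rm (i)}] We have
$$V_t(f(K))\le V_t(K),$$
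with equality if and only if $|f(x)-f(x')|=|x-x'|$ for all $x,x'\in K^*$.
\item[{\rm (ii)}] If $z,z'\in\R^d$ satisfy $|z'-f(x)|\ge|z-x|$ for all $x\in K$, then
$$P_{z'}[\sigma_{f(K)}\le t]\le P_z[\sigma_K\le t].$$
\end{enumerate}
\end{Thm}

In the second theorem balls are moved instead of points. Contracting the centres need not contract the union of the balls, so this is a different problem. Each ball is attached to the path at a time of its own, and the path may be pinned. A family of continuous curves $c_\al:[0,1]\to\R^d$ is called a {\it continuous contraction} if every distance $|c_\al(\theta)-c_\be(\theta)|$ is nonincreasing in $\theta$.

\begin{Thm}\label{thm2}
Let $X$ be either $B$ or $b$. Let $\al$ range over a countable set, let $s_\al\in[0,t]$ and $r_\al>0$, and let $(c_\al)$ be a continuous contraction. Then
$$
\theta\longmapsto E\Big[\Vol\bigcup_\al\big(X_{s_\al}+c_\al(\theta)+U(r_\al)\big)\Big]
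$$
is nonincreasing.
\end{Thm}

\begin{Cor}\label{cor1}
Let $r,t>0$, and let $X$ be either $B$ or $b$.
\begin{enumerate}
\item[{\rm (i)}] $E[\Vol S_t(U(r))\,|\,B_t=x]$ is a nondecreasing function of $|x|$.
\item[{\rm (ii)}] For every continuous $g:[0,t]\to\R^d$, the expected volume of $\bigcup_{s\le t}(X_s+\lambda g(s)+U(r))$ is nondecreasing in $\lambda\ge0$.
\item[{\rm (iii)}] Let $K$ be compact, and let the curves $\theta\mapsto f_\theta(x)$, $x\in K$, form a continuous contraction with $f_0(x)=x$. Then the expected volume of $\bigcup_{s\le t}(X_s+f_\theta(K)+U(r))$ is nonincreasing in $\theta$. The same holds with $U(r)$ omitted.
\end{enumerate}
\end{Cor}

For a set of arbitrary shape we compare a general end point with the end point $0$. Here the comparison applies to the distribution of the volume.

\begin{Thm}\label{thm3}
Let $K$ be compact and let $(g_s)_{0\le s\le t}$ be a continuous family of isometries of $\R^d$. Put
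$$
W=\Vol\bigcup_{s\le t}(b_s+K),\qquad W^g=\Vol\bigcup_{s\le t}(b_s+g_sK).
$$
Then $E[e^{-\lambda W^g}]\le E[e^{-\lambda W}]$ for every $\lambda>0$, and $E[W^g]\ge E[W]$. In particular,
\begin{equation}\label{pinmin}
E[\Vol S_t(K)\,|\,B_t=x]\ge E[\Vol S_t(K)\,|\,B_t=0]\qquad(x\in\R^d).
\end{equation}
\end{Thm}

The three proofs are independent. For Theorem \ref{thm1} we lift the space-time distribution of the last visit from $f(K)$ to $K$. Theorem \ref{thm2} follows from an exact formula which writes the differential of the expected volume as a nonnegative combination of the differentials of the distances between the centres. Theorem \ref{thm3} is reduced to an inequality for traces.

\medskip\noindent
{\sc Remark 1.}~ The Kneser--Poulsen conjecture states that the volume of a finite union of balls does not increase when the centres are contracted. Csik\'os \cite{Cs} proved it for continuous contractions, and Bezdek and Connelly \cite{BC} proved it in the plane. See \cite{AL,ABPR} for recent progress in higher dimensions. Csik\'os's theorem is the case $s_\al\equiv0$ of Theorem \ref{thm2}. The conjecture can be written as
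$$\Vol(f(K)+U(r))\le\Vol(K+U(r)).$$
Theorem \ref{thm1} says that this inequality holds in the mean, for all $d$ and all contractions, when the ball is replaced by a Brownian path.

\medskip\noindent
{\sc Remark 2.}~ Two natural strengthenings are not proved here. One is Theorem \ref{thm2} for arbitrary contractions, which would contain the full Kneser--Poulsen conjecture. The other is Theorem \ref{thm1}(i) for the bridge, where we obtain the inequality only for continuous contractions.

\medskip
Much of the work on the mean volume is asymptotic. For free Brownian motion it goes back to Spitzer \cite{S} and Le Gall \cite{LG}, and for the closed bridge to van den Berg and Bolthausen \cite{BB}. Our starting point is the theorem of Uchiyama \cite{U1} that, for $d=2$ and $|x|=O(\sqrt t)$,
$$
E[\Vol S_t(U(r))\,|\,B_t=x]=2\pi tN\Big(\frac{\kappa t}{r^2}\Big)
+\frac{\pi|x|^2}{(\log t)^2}\Big[\log\frac{t}{|x|^2\vee1}+O(1)\Big]+O(1)
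$$
as $t\to\infty$. Here $N$ is Ramanujan's function and $\kappa$ is an explicit constant. That paper raises the question of general compact sets, and asymptotics for such sets are given in \cite{U2}. Hamana and Matsumoto \cite{HM} give a formula for a ball with constant drift. We study the same two variables, the set and the end point, at fixed time. Corollary \ref{cor1}(i) shows that the growth in $|x|$ seen in the second term above is an exact monotonicity, and (\ref{pinmin}) fixes the sign of the correction for every compact set.

The closest result at fixed time is the isoperimetric inequality of Peres and Sousi \cite{PS}, extended to L\'evy processes in \cite{DSS}. It implies that adding a drift increases the expected volume of the sausage of a ball. This is the comparison with $\lambda=0$ in Corollary \ref{cor1}(ii) for $X=B$. Its lattice version, known as the Pascal principle, is due to Moreau, Oshanin, B\'enichou and Coppey \cite{MOBC}. These results compare a configuration with a symmetric one, whereas in Theorems \ref{thm1} and \ref{thm2} neither configuration need have any symmetry. Peres and Sousi also ask whether zero drift is optimal for a set of arbitrary shape. Theorem \ref{thm3} gives an affirmative answer for the bridge with continuous drift; it makes no assertion about free Brownian motion.

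That contractions decrease Newtonian and logarithmic capacity is classical \cite{La}. Eremenko \cite{Er} proved the related statement, proposed by Glasser and Davison, that two balls lose less heat in the steady state when they are closer together. Theorem \ref{thm1} is the time-dependent form of these facts. Its inequality has a short proof once $V_t(K)$ is viewed as the thermal capacity \cite{W} of $K\times[0,t]$, and we use Chung's last exit method \cite{Ch} for this. The formula behind Theorem \ref{thm2} extends that of Csik\'os. To derive it we use the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS} and Dynkin \cite{D}, in the integration by parts form of \cite{BHS}. The use of H\"older's inequality in Theorem \ref{thm3} is the device familiar from chessboard estimates in statistical mechanics.

We write $p_u(z)=(2\pi u)^{-d/2}e^{-|z|^2/2u}$ for $u>0$, and put $p_u=0$ for $u\le0$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. The constant $C$ may change from line to line.

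Section 2 contains the proof of Theorem \ref{thm1}. The differential formula is established in Section 3. Theorems \ref{thm2} and \ref{thm3} and Corollary \ref{cor1} are proved in Section 4. Section 5 gives some applications.

\section{Proof of Theorem \ref{thm1}}

Fix $t>0$. For $s\in\R$ let $P_{z,s}$ be the law of Brownian motion $(B_u)_{u\ge s}$ with $B_s=z$. Let $\tau_K$ and $\gamma_K$ be the first and the last $u\in[s\vee0,t]$ at which $B_u\in K$. If there is no such $u$, put $\tau_K=\infty$ and $\gamma_K=-\infty$.

Under the $\sigma$-finite measure $\PP=\int P_{z,-1}\,dz$, each $B_u$ is distributed according to Lebesgue measure. Since $z\in S_t(K)$ exactly when $z-B$ visits $K$ during $[0,t]$, we have
\begin{equation}\label{VP}
V_t(K)=\PP[\tau_K<\infty].
\end{equation}
Let $\nu_K$ and $\mu_K$ be the distributions under $\PP$ of $(B_{\tau_K},\tau_K)$ and $(B_{\gamma_K},\gamma_K)$ on this event. Both are measures on $K\times[0,t]$ of total mass $V_t(K)$. The potential of a finite measure $m$ on $\R^d\times[0,t]$ is
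$$
Gm(z,s)=\int p_{u-s}(y-z)\,m(dy,du).
$$

\begin{Lem}\label{last}
For all $(z,s)$ we have $G\mu_K(z,s)=P_{z,s}[\gamma_K>s]$. In particular $G\mu_K\le1$.
\end{Lem}

\pf Write $\gamma=\gamma_K$ and $h_\e(y,u)=\e^{-1}P_{y,u}[u<\gamma\le u+\e]$. Let $\varphi$ be continuous with compact support in $\R^d\times(s,\infty)$. The event $\{u<\gamma\le u+\e\}$ depends only on the path after time $u$. Hence the Markov property gives
$$
\iint p_{u-s}(y-z)\varphi(y,u)h_\e(y,u)\,dy\,du
=E_{z,s}\Big[\frac1\e\int_{(\gamma-\e)\vee s}^{\gamma}\varphi(B_u,u)\,du;\ \gamma>s\Big].
$$
As $\e\downarrow0$ the right side tends to $E_{z,s}[\varphi(B_\gamma,\gamma);\gamma>s]$.

The kernel $p_{u-s}(y-z)$ is positive and continuous for $u>s$, and $s$ is arbitrary. Therefore the measures $h_\e\,dy\,du$ converge vaguely on $\R^{d+1}$. Their limit $\mu$ does not depend on $(z,s)$, and
$$
P_{z,s}[(B_\gamma,\gamma)\in(dy,du),\ \gamma>s]=p_{u-s}(y-z)\,\mu(dy,du).
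$$
Taking $s=-1$ and integrating over $z$ shows that $\mu=\mu_K$. \qed

\begin{Lem}\label{dom}
Let $m$ be a finite measure on $K\times[0,t]$. Let $D\ge0$ be lower semicontinuous on $\R^{d+1}$, and suppose that $Gm+D\le1$ everywhere. Then, for $(z,s)\notin K\times[0,t]$,
$$
Gm(z,s)\le E_{z,s}\big[1-D(B_{\tau_K},\tau_K);\ \tau_K<\infty\big].
$$
\end{Lem}

\pf The function $Gm$ is bounded and vanishes for $s\ge t$. Off $K\times[0,t]$ it is smooth and satisfies $(\partial_s+\frac12\Delta)Gm=0$. Let $\tau_n$ be the first time $u\ge s$ at which $(B_u,u)$ is within distance $1/n$ of $K\times[0,t]$. By It\^o's formula and optional stopping,
$$
Gm(z,s)=E_{z,s}[Gm(B_{\tau_n},\tau_n);\tau_n<\infty]
\le E_{z,s}[1-D(B_{\tau_n},\tau_n);\tau_n<\infty].
$$
The events $\{\tau_n<\infty\}$ decrease to $\{\tau_K<\infty\}$, and on the latter event $\tau_n\uparrow\tau_K$. The function $1-D$ is upper semicontinuous with values in $[0,1]$. The assertion follows from the reverse Fatou lemma. \qed

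The next lemma is needed only for the case of equality.

\begin{Lem}\label{supp}
The measure $\mu_K$ is carried by $K^*\times[0,t]$, and $V_t(K^*)=V_t(K)$. If $x\in K^*$, then $(x,0)$ lies in the support of $\nu_K$ and $(x,t)$ lies in the support of $\mu_K$.
\end{Lem}

\pf The first two assertions hold because $K\setminus K^*$ is polar.

Let $x\in K^*$ and $0<\e<t$. The set $A=K\cap(x+\overline{U(\e)})$ is non-polar. By continuity of the paths there are a starting point and rational numbers $q>0$ and $0<\delta<\e$ with the following property: with positive probability, during $[q,q+\delta]$ the path visits $A$ and remains in $x+U(2\e)$.

The position at time $q$ has a density. So the same behaviour has positive $\PP$-measure on each of the intervals $[0,\delta]$ and $[t-\delta,t]$. It follows that $\nu_K$ charges $(x+U(2\e))\times[0,\e]$ and that $\mu_K$ charges $(x+U(2\e))\times[t-\e,t]$. \qed

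\noindent{\it Proof of the inequalities.}~
By Kirszbraun's theorem \cite{K}, a contraction from a subset of $\R^d$ into $\R^d$ extends to a contraction of all of $\R^d$. We fix such an extension of $f$.

Put $L=f(K)$. Choose a Borel map $\psi:L\to K$ with $f(\psi(y))=y$, for instance by taking the lexicographically first point of $K\cap f^{-1}(y)$. Let $m$ be the image of $\mu_L$ under $(y,u)\mapsto(\psi(y),u)$. For all $x\in\R^d$ and $y\in L$ we have $|f(x)-y|\le|x-\psi(y)|$. Hence the integrand in
\begin{equation}\label{D1}
D_1(x,s)=\int\big[p_{u-s}(y-f(x))-p_{u-s}(\psi(y)-x)\big]\,\mu_L(dy,du)
\end{equation}
is nonnegative, and Lemma \ref{last} gives
\begin{equation}\label{lift}
Gm(x,s)+D_1(x,s)=G\mu_L(f(x),s)\le1.
\end{equation}
In particular, Lemma \ref{dom} applies with $D=0$. Together with (\ref{VP}) it gives
$$
V_t(L)=m(K\times[0,t])=\int Gm(z,-1)\,dz\le V_t(K).
$$

For (ii) we may suppose that $z\notin K$. The hypothesis then implies $z'\notin L$, and it gives $|z'-y|\ge|z-\psi(y)|$ for $y\in L$. By Lemmas \ref{last} and \ref{dom},
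$$
P_{z'}[\sigma_L\le t]=G\mu_L(z',0)\le Gm(z,0)\le P_z[\sigma_K\le t].
$$

\medskip\noindent{\it The case of equality.}~
If $f$ preserves distances on $K^*$, then $f(K^*)$ is congruent to $K^*$. Hence $V_t(L)\ge V_t(f(K^*))=V_t(K^*)=V_t(K)$, and equality holds.

For the converse, note that the integrand in (\ref{D1}) is nonnegative, continuous in $(x,s)$ for $s<u$, and zero for $s\ge u$. It is therefore lower semicontinuous, and so is $D_1$ by Fatou's lemma. Put
$$
D_2(x,s)=\big[1-G\mu_L(f(x),s)\big]\,\mathbf 1(f(x)\notin L^*).
$$
By Lemma \ref{supp}, $G\mu_L$ is continuous on $(\R^d\setminus L^*)\times\R$. By Lemma \ref{last} it is less than $1$ there, since with positive probability the path stays until time $t$ in a ball disjoint from $L^*$. Thus $D_2$ is lower semicontinuous, and it is positive exactly where $f(x)\notin L^*$.

By (\ref{lift}) we may apply Lemma \ref{dom} with $D=D_1+D_2$. Integrating over $z$ at $s=-1$, we obtain
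\begin{equation}\label{deficit}
V_t(K)-V_t(L)\ge\int(D_1+D_2)\,d\nu_K.
\end{equation}

Suppose that the left side is zero. Then $D_1+D_2$ vanishes on the support of $\nu_K$, hence at $(x,0)$ for every $x\in K^*$. For each such $x$ this means that $f(x)\in L^*$ and that
\begin{equation}\label{eq}
|x-\psi(y)|=|f(x)-y|\quad\mbox{for $\mu_L$-almost all $(y,u)$ with $u>0$}.
\end{equation}
Let $x,x'\in K^*$. By Lemma \ref{supp}, the point $(f(x'),t)$ lies in the support of $\mu_L$. So there are $y_n\to f(x')$ for which the identity in (\ref{eq}) holds both for $x$ and for $x'$. The identity for $x'$ gives $\psi(y_n)\to x'$. The identity for $x$ then gives $|x-x'|=|f(x)-f(x')|$. \qed

\section{Preliminary results on Gaussian networks}

Let $n\ge2$, and let $a_{jk}=a_{kj}\ge0$, $j\ne k$, be the conductances of a connected graph on $\{1,\dots,n\}$. Put $Q_{jk}=-a_{jk}$ for $j\ne k$ and $Q_{jj}=\sum_{k\ne j}a_{jk}$. On $(\R^d)^n$ consider a measure
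\begin{equation}\label{net}
\Lambda(dx)=\mbox{const}\cdot\exp\Big(-\frac12\sum_{j<k}a_{jk}|x_j-x_k|^2\Big)\,dx_1\cdots dx_n.
\end{equation}
It is invariant when one isometry is applied to all the $x_j$. On any set where one of the $x_j$ is bounded, it is finite and has Gaussian tails.

For $\al=1,\dots,N$ fix a vertex $i(\al)$, a number $r_\al>0$, and a smooth nondecreasing function $\phi_\al:\R\to[0,1]$ equal to $1$ on $[r_\al^2,\infty)$. Several indices may share a vertex. Put $\Phi(\rho)=\prod_\al\phi_\al(\rho_\al)$, and denote the partial derivatives of $\Phi$ by $\Phi_\al$ and $\Phi_{\al\be}$. Then
\begin{equation}\label{sign}
\Phi_{\al\be}\ge0\ \ (\al\ne\be),\qquad \Phi_\al=\Phi_{\al\be}=0\ \mbox{ when }\rho_\al\ge r_\al^2.
\end{equation}
For $c=(c_1,\dots,c_N)\in(\R^d)^N$ define
$$
F(c)=\int\big(1-\Phi(\rho)\big)\,d\Lambda,\qquad \rho_\al=|x_{i(\al)}-c_\al|^2.
$$
The function $F$ is smooth, and it is unchanged when one isometry is applied to all the $c_\al$.

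Let $Y$ be the continuous-time Markov chain with jump rates $a_{jk}$, and write $\mathsf E_j$ for its expectation when started at $j$. Let $L_v=(L_v^1,\dots,L_v^n)$ be its occupation times up to time $v$. For $\ell\in[0,\infty)^n$ put
$$
\rho^\ell_\al=|x_{i(\al)}-c_\al|^2+2\ell_{i(\al)},\qquad
w_{\al\be}(\ell)=\int\Phi_{\al\be}(\rho^\ell)\,d\Lambda.
$$

\begin{Prop}\label{formula}
For $\al\ne\be$ the numbers
$$
\omega_{\al\be}(c)=\int_0^\infty\mathsf E_{i(\al)}\big[w_{\al\be}(L_v);\ Y_v=i(\be)\big]\,dv
$$
are finite, nonnegative and symmetric in $\al,\be$. Moreover,
\begin{equation}\label{grad}
\nabla_{c_\al}F(c)=4\sum_{\be\ne\al}\omega_{\al\be}(c)\,(c_\al-c_\be).
\end{equation}
Equivalently, $dF=2\sum_{\al<\be}\omega_{\al\be}\,d|c_\al-c_\be|^2$.
\end{Prop}

\pf Fix $c$ and $\al$, and write $i=i(\al)$. By (\ref{sign}), for $\be\ne\al$ the function $w_{\al\be}$ is nonnegative and bounded, and it vanishes when $2\ell_i\ge r_\al^2$. Since the chain is finite and irreducible, the time it needs to reach $2L^i_v=r_\al^2$ has finite mean. Thus $0\le\omega_{\al\be}<\infty$. The chain is reversible for counting measure, and reversing a path does not change its occupation times. Hence $\omega_{\al\be}=\omega_{\be\al}$.

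Consider the vector-valued function
$$
M(j,\ell)=\int(x_j-c_\al)\,\Phi_\al(\rho^\ell)\,d\Lambda.
$$
It is smooth in $\ell$, it is bounded together with its first derivatives, and it vanishes when $2\ell_i\ge r_\al^2$. Differentiation under the integral gives $\nabla_{c_\al}F=2M(i,0)$.

The rows of $Q$ sum to zero, and the logarithmic gradient in $x_j$ of the density of $\Lambda$ is $-\sum_kQ_{jk}x_k$. Integration by parts in $x_j$ therefore yields
$$
\sum_kQ_{jk}M(k,\ell)=\int\nabla_{x_j}\big[\Phi_\al(\rho^\ell)\big]\,d\Lambda
=2\sum_{\be:\,i(\be)=j}\int(x_j-c_\be)\,\Phi_{\al\be}(\rho^\ell)\,d\Lambda.
$$
On the other hand,
$$
\frac{\partial M}{\partial\ell_j}(j,\ell)=2\sum_{\be:\,i(\be)=j}\int(x_j-c_\al)\,\Phi_{\al\be}(\rho^\ell)\,d\Lambda.
$$
Subtracting, we find
\begin{equation}\label{gen}
\frac{\partial M}{\partial\ell_j}(j,\ell)-\sum_kQ_{jk}M(k,\ell)
=-2\sum_{\be\ne\al:\,i(\be)=j}(c_\al-c_\be)\,w_{\al\be}(\ell).
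\end{equation}
The term with $\be=\al$, the only one for which $\Phi_{\al\be}$ can be negative, has cancelled.

The left side of (\ref{gen}) is the generator of the Markov process $(Y_v,L_v)$ applied to $M$. Consequently,
$$
M(i,0)=\mathsf E_i[M(Y_T,L_T)]
+2\sum_{\be\ne\al}(c_\al-c_\be)\int_0^T\mathsf E_i\big[w_{\al\be}(L_v);\ Y_v=i(\be)\big]\,dv.
$$
As $T\to\infty$ we have $L^i_T\to\infty$ almost surely, so the first term on the right tends to zero. This proves (\ref{grad}). \qed

Formula (\ref{grad}) shows at once that $F$ is nonincreasing along a differentiable contraction. The next lemma removes the need for differentiability.

\begin{Lem}\label{cont}
If $c(\theta)$, $0\le\theta\le1$, is a continuous contraction, then $F(c(\theta))$ is nonincreasing.
\end{Lem}

\pf By translation invariance we may suppose that $c_1(\theta)=0$ for all $\theta$. The function
$$\Sigma(\theta)=\sum_{\al<\be}|c_\al(\theta)-c_\be(\theta)|^2$$
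is continuous and nonincreasing. Fix $\theta<\theta'$ and put $\delta=\Sigma(\theta)-\Sigma(\theta')$. Regard $c=c(\theta)$ and $c'=c(\theta')$ as $d\times N$ matrices, with Gram matrices $A=c^{\mathsf T}c$ and $A'=c'^{\mathsf T}c'$. Each squared distance changes by at most $\delta$, so $\|A-A'\|_1\le C\delta$.

By polar decomposition, $c'c^{\mathsf T}$ and $\sqrt{A'}\sqrt A$ have the same nonzero singular values. Therefore
\begin{align*}
\min_{R\in O(d)}\|Rc'-c\|_2^2&=\Tr A+\Tr A'-2\|\sqrt{A'}\sqrt A\|_1\\
&\le\|\sqrt A-\sqrt{A'}\|_2^2\ \le\ \|A-A'\|_1.
\end{align*}
The last step is the Powers--St{\o}rmer inequality \cite{PoS}, valid for all positive semidefinite $A$ and $A'$. After applying an orthogonal map to $c'$, which changes neither $F(c')$ nor the distances, we have $\|c'-c\|_2^2\le C\delta$.

Put $\bar c=(c+c')/2$. All these configurations lie in a fixed bounded set. Taylor's formula at $\bar c$ and (\ref{grad}) give
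\begin{align*}
F(c')-F(c)&=\nabla F(\bar c)\cdot(c'-c)+O(\|c'-c\|_2^3)\\
&=2\sum_{\al<\be}\omega_{\al\be}(\bar c)\big(|c'_\al-c'_\be|^2-|c_\al-c_\be|^2\big)+O(\delta^{3/2}).
\end{align*}
The sum is nonpositive. Hence
$$
F(c(\theta'))-F(c(\theta))\le C\big(\Sigma(\theta)-\Sigma(\theta')\big)^{3/2},
$$
with $C$ independent of $\theta$ and $\theta'$. Now add these inequalities over a partition of any subinterval of $[0,1]$. Since $\Sigma$ is continuous and monotone, the sum of the right sides tends to zero with the mesh. \qed

\section{Wiener sausages with drift and for Brownian bridges}

\subsection{The case of balls}

{\it Proof of Theorem \ref{thm2}.}~ By monotone convergence it suffices to treat finitely many balls.

Suppose first that $X=B$. Choose times $0=t_1<\dots<t_n\le t$, with $n\ge2$, which include all the $s_\al$, and define $i(\al)$ by $t_{i(\al)}=s_\al$. Let $\Lambda$ be the image of $dz\otimes P$ under the map with coordinates $x_j=z-X_{t_j}$. It has the form (\ref{net}), with
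$$a_{j,j+1}=1/(t_{j+1}-t_j)$$
and no other edges.

If $X=b$, first replace every $s_\al$ equal to $t$ by $0$; this is allowed because $b_t=b_0$. Then choose the times so that $t_n<t$. Again $\Lambda$ has the form (\ref{net}), with $1/(t-t_n)$ added to the conductance between $n$ and $1$.

In both cases take $\phi_\al$ to vanish on $(-\infty,r_\al^2-\e]$. As $\e\downarrow0$, dominated convergence gives
$$
F(c)=E\int\Big(1-\prod_\al\phi_\al(|z-X_{s_\al}-c_\al|^2)\Big)dz
\ \longrightarrow\ E\Big[\Vol\bigcup_\al\big(X_{s_\al}+c_\al+U(r_\al)\big)\Big].
$$
The theorem now follows from Lemma \ref{cont}. \qed

\noindent{\it Proof of Corollary \ref{cor1}.}~
For (ii), fix $\lambda_0>0$. Let the $s_\al$ form a countable dense subset of $[0,t]$, and put $r_\al=r$ and $c_\al(\theta)=(1-\theta)\lambda_0g(s_\al)$. This is a continuous contraction. Since the balls are open and the paths are continuous, the union over $\al$ equals the union over all $s\le t$. Theorem \ref{thm2} gives monotonicity on $[0,\lambda_0]$.

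Given $B_t=x$, the path has the law of $b_s+(s/t)x$. So (i) follows from (ii) and rotation invariance.

For (iii), let $(x_\al,s_\al)$ be a countable dense subset of $K\times[0,t]$, and put $c_\al(\theta)=f_\theta(x_\al)$. Each $f_\theta$ is a contraction and hence continuous. Thus the union in Theorem \ref{thm2} is the open $r$-neighbourhood of the compact set $X[0,t]+f_\theta(K)$. The last assertion follows on letting $r\downarrow0$. \qed

\subsection{The case of an arbitrary compact set}

For bounded open sets $A_1,\dots,A_n$ and $\lambda>0$ put
$$
J(A_1,\dots,A_n)=E\exp\Big(-\lambda\Vol\bigcup_{k=1}^n(b_{kt/n}+A_k)\Big).
$$

\begin{Lem}\label{holder}
$\displaystyle J(A_1,\dots,A_n)\le\frac1n\sum_{k=1}^nJ(A_k,\dots,A_k)$.
\end{Lem}

\pf Let $\pi$ be the projection of $\R^d$ onto the torus $\R^d/R\Z^d$. Let $\Pi$ be a Poisson point process of intensity $\lambda$ on this torus. On its $L^2$ space let $H$ be the transition operator of Brownian motion for time $t/2n$. Let $\chi_k$ be multiplication by the indicator of
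$$\{z:(z+\pi A_k)\cap\Pi=\emptyset\}.$$
The operators $T_k=H\chi_kH$ are nonnegative and of trace class. H\"older's inequality for Schatten norms \cite{Si}, followed by the inequality of the arithmetic and geometric means, gives
\begin{equation}\label{tr}
\Tr(T_1\cdots T_n)\le\prod_{k=1}^n(\Tr T_k^n)^{1/n}\le\frac1n\sum_{k=1}^n\Tr T_k^n.
\end{equation}

By cyclicity, the left side equals $\Tr(H^2\chi_1\cdots H^2\chi_n)$. This is an integral over Brownian loops on the torus. Lift the loops to $\R^d$ and average over $\Pi$. The mean of the left side of (\ref{tr}) is then
$$
R^d\sum_{y\in R\Z^d}p_t(y)\,
E\Big[\exp\Big(-\lambda\Vol\,\pi\bigcup_{k=1}^n(B_{kt/n}+A_k)\Big)\,\Big|\,B_t=y\Big].
$$
Divide by $R^dp_t(0)$ and let $R\to\infty$. The sum of the terms with $y\ne0$ tends to zero. The term with $y=0$ tends to $J(A_1,\dots,A_n)$ by bounded convergence, because $\pi$ is injective on any given bounded set when $R$ is large. The same computation applies to each $\Tr T_k^n$. \qed

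\noindent{\it Proof of Theorem \ref{thm3}.}~
Put $A=K+U(\e)$ and $A_k=g_{kt/n}A$. The law of $b$ is invariant under orthogonal maps, so $J(A_k,\dots,A_k)=J(A,\dots,A)$ for every $k$. Lemma \ref{holder} therefore gives
$$J(A_1,\dots,A_n)\le J(A,\dots,A).$$
Let $n\to\infty$ along powers of $2$. The two unions increase to the open $\e$-neighbourhoods of the compact sets whose volumes are $W^g$ and $W$. Letting $\e\downarrow0$ next, we obtain $E[e^{-\lambda W^g}]\le E[e^{-\lambda W}]$.

Since $(1-e^{-\lambda w})/\lambda\uparrow w$ as $\lambda\downarrow0$, the inequality for the means follows. To obtain (\ref{pinmin}), let $g_s$ be translation by $(s/t)x$. \qed

\section{Some consequences for sausages and hitting times}

Let $I_a$ denote a segment of length $a$.

\begin{Cor}
Let $d=2$ and $t>0$. If $K$ is a continuum of diameter $a>0$, then $V_t(K)\ge V_t(I_a)$. If $K$ is the image of a curve of length $a>0$, then $V_t(K)\le V_t(I_a)$. In either case equality holds only when $K$ is a segment of length $a$.
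\end{Cor}

\pf In the first case, project $K$ orthogonally onto the line through two of its points at distance $a$. The image is a segment of length $a$. In the second case, the parametrization by arc length is a contraction of $I_a$ onto $K$.

Every point of a nondegenerate planar continuum lies in arbitrarily small nondegenerate subcontinua, and these are non-polar. So such a continuum $K$ satisfies $K^*=K$, and likewise $I_a^*=I_a$. Both assertions, with their cases of equality, now follow from Theorem \ref{thm1}(i). \qed

The quantity $V_t(K)-\Vol K$ is the heat emitted up to time $t$ by a body $K$ held at temperature one in an initially cold medium. The next result extends the theorem of \cite{Er} on two balls to finite times and arbitrary shapes.

\begin{Cor}
Let $e$ be a unit vector, and let $K_1\subset\{x\cdot e\le0\}$ and $K_2\subset\{x\cdot e\ge0\}$ be non-polar compact sets. Put $K(a)=K_1\cup(K_2+ae)$ for $a\ge0$. For every $t>0$, $V_t(K(a))$ is strictly increasing in $a$, and $E[\Vol S_t(K(a))\,|\,B_t=0]$ is nondecreasing in $a$.
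\end{Cor}

\pf For $x_1\in K_1$ and $x_2\in K_2$, the distance $|x_2+ae-x_1|$ is strictly increasing in $a\ge0$. Decreasing $a$ is therefore a continuous contraction. It strictly shortens the distances between the nonempty sets $K_1^*$ and $K_2^*+ae$. Apply Theorem \ref{thm1}(i) and Corollary \ref{cor1}(iii). \qed

Finally, Theorem \ref{thm1}(ii) contains a fixed-time form of Beurling's projection theorem, which is usually obtained by circular symmetrization. Let $d=2$, let $e$ be a unit vector, and take $f(x)=|x|e$ and $z'=-|z|e$. Then $|z'-f(x)|=|z|+|x|\ge|z-x|$, so
$$
P_z[\sigma_K\le t]\ge P_{-|z|e}[\sigma_{f(K)}\le t]\qquad(t>0).
$$

\end{document}
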